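\documentclass[reqno,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{quest*}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ah}{\widehat{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[Recursions of coloured Jones polynomials]{Recursions of coloured Jones polynomials, $K_2$, and Newton polygons at $q=1$}
\author{Claude}
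\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Newton polygon of the minimal recursion of the coloured Jones polynomials of a knot. For every knot, we show that the non-vertical sides of this polygon are unchanged when $q$ is specialized to any non-zero complex number. Hence every Jones slope is visible at $q=1$, and the AJ conjecture for a knot implies the slope conjecture for that knot. The curve obtained at $q=1$ always satisfies the $K_2$ condition, so it has cyclotomic edge polynomials and coefficients $\pm1$ in the corners. The vertical sides can shrink, and we give a knot for which they do.
\end{abstract}

\maketitle

\section{Introduction}

This article brings together the coloured Jones polynomials of knots, the arithmetic of $q$-difference equations at roots of unity, and the group $K_2$ of a function field.

Our goal is to find out what is lost when one puts $q=1$ in the recursion satisfied by the coloured Jones polynomials. Readers who want the answer first may turn to Theorems \ref{thm:polygon}, \ref{thm:K2} and \ref{thm:notgood}.

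Let $K\subset S^3$ be a knot. For $n\geq1$, let $J_K(n)\in\ZZ[q^{\pm1}]$ be its Jones polynomial coloured by the $n$-dimensional irreducible $\mathfrak{sl}_2$ module. We use the zero framing, and normalize so that the unknot has value $1$. Define operators on sequences by
\[
(Mf)(n)=q^nf(n),\qquad (Lf)(n)=f(n+1).
\]
Garoufalidis--L\^e \cite{GarLe} proved that $J_K$ satisfies a linear recursion. We write the one of minimal order as
\[
\Ah_K=\sum_{i=0}^d a_i(q,M)L^i,
\]
with coprime $a_i\in\ZZ[q,M]$. Its \emph{Newton polygon} is the convex hull of the points $(i,j)$ such that $M^j$ occurs in $a_i$.

Two conjectures of Garoufalidis relate this operator to geometry. The AJ conjecture \cite{Gar-AJ} asserts that $\Ah_K|_{q=1}$ is the $A$-polynomial of $K$, up to a factor depending only on $M$. The slope conjecture \cite{Gar-slopes} asserts that the quadratic growth of the degree of $J_K(n)$ is given by boundary slopes of essential surfaces. The sides of the Newton polygon of the $A$-polynomial give boundary slopes \cite{CCGLS}, and those of $\Ah_K$ govern the degree of $J_K(n)$ \cite{Gar-degree}. However, the first conjecture concerns the polygon \emph{after} putting $q=1$, and the second concerns the polygon \emph{before} doing so. This leads to the following problem.

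\begin{quest*}
Does the Newton polygon of $\Ah_K$ survive the specialization $q=1$? Does the resulting polynomial have the special properties of an $A$-polynomial?
\end{quest*}

The first part goes back to \cite{Gar-tropical}, where an operator is called \emph{good} if its polygon survives, and where the expected picture is verified for the knots $4_1$, $5_2$ and $6_1$. It is not a formal consequence of $q$-holonomicity. For instance, the sequence $\prod_{0\leq k<n}(1+(1-q)q^k)$ has quadratically growing degree, yet its recursion $L-1-(1-q)M$ collapses to $L-1$. As for the second part, the symbol $\{x,y\}$ is torsion in $K_2$ of each component of an $A$-polynomial curve \cite{CCGLS}. Gukov--Su\l kowski \cite{GukSul} argued on physical grounds that this condition should be necessary for a curve to have a quantization.

Both parts can be checked whenever $\Ah_K$ is known explicitly, as in the work of Hikami on torus knots \cite{Hik} and of Garoufalidis--Sun on twist knots \cite{GarSun}. For many two-bridge knots, L\^e \cite{Le-AJ} and L\^e--Zhang \cite{LeZha} identified $\Ah_K|_{q=1}$ by means of skein modules. For an arbitrary knot, Detcherry--Garoufalidis \cite{DetGar} proved one inclusion of the AJ conjecture for a version of $\Ah_K$ which depends on a diagram and which is conjectured to agree with $\Ah_K$.

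We answer the question for $\Ah_K$ itself. For every knot, the order and all the non-vertical sides survive, at $q=1$ and at every other non-zero value of $q$. The $K_2$ condition always holds. Goodness in the literal sense can fail, but only through a shortening of the vertical sides, which play no role in either conjecture. We neither prove nor assume the two conjectures.

The only knot-theoretic input for the positive results is the $R$-matrix state sum, which writes $J_K$ as a $q$-hypergeometric multisum. To obtain a recursion for such a sum, one eliminates the summation variables \cite{WilZei}. Elimination divides by polynomials in $q$ over which one has no control, and these may vanish at $q=1$.

Our first step is therefore to move away from $q=1$. At a root of unity the quantum torus has a large centre, and a module has a support in an ordinary torus. Elimination can go wrong at only finitely many roots of unity. At all the others, we show that the support lies in one fixed variety which satisfies the $K_2$ condition. This is Theorem \ref{thm:admissible}. Such supports are the analogues of the $p$-supports of $\mathcal{D}$-modules studied by Kontsevich \cite{Kon} and Bitoun \cite{Bit}. For the connection between $q$-factorials and the Steinberg relation, see \cite{Gar-qterms}.

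The second step is to come back. Every non-zero algebraic number is congruent, modulo a large prime, to infinitely many roots of unity. We use the curvature of the recursion to carry its Newton polygon across this congruence. The use of curvatures follows Katz \cite{Kat} and Di Vizio \cite{DiV}, and the passage between $p$-adically close roots of unity is familiar from Habiro's work \cite{Hab}. This gives Theorems \ref{thm:polygon} and \ref{thm:K2}, and the consequence for Jones slopes is Corollary \ref{cor:slopes}.

The third step is a counterexample to literal goodness. It is a connected sum of eight torus knots, and it is given in Section \ref{sec:vertical}.

Section \ref{sec:prelim} sets up the algebraic notation. Some problems left open are listed in Section \ref{sec:questions}.

\section{Preliminaries on quantum tori and symbols}
\label{sec:prelim}

Throughout, ``almost all'' means ``all but finitely many''. Varieties are over $\Qb$.

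\subsection{Quantum tori}
Let $R=\Qb[q^{\pm1}]$. Let $\cW_r$ be the $R$-algebra with invertible generators $M_1,\dots,M_r,L_1,\dots,L_r$, where $L_iM_i=qM_iL_i$ and all other pairs of generators commute. It acts on functions $f:\ZZ^r\to\Qb(q)$: the operator $M_i$ multiplies by $q^{n_i}$, and $L_i$ replaces $n_i$ by $n_i+1$.

The algebra $\cW_r$ is an iterated skew Laurent extension of $R$, so it is Noetherian. The same is true of the subalgebra obtained by omitting one generator and its inverse.

\begin{lem}\label{lem:torsion}
A finitely generated module over one of these algebras has no $(q-\zeta)$-torsion for almost all $\zeta\in\Qb^\times$.
\end{lem}
\begin{proof}
Since $R$ is central, the $R$-torsion is a submodule. It is finitely generated, and hence is killed by one non-zero element of $R$.
\end{proof}

\subsection{Supports at roots of unity}
Let $\zeta$ be a root of unity of order $m$. The elements
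\[
x_i=M_i^m,\qquad y_i=L_i^m
\]
are central in $\cW_r/(q-\zeta)$. We regard them as coordinates on a torus $T_r=(\Qb^\times)^{2r}$, which is the same for all $\zeta$. For a finitely generated $\cW_r$ module $N$, put $N_\zeta=N/(q-\zeta)N$. This is a finite module over the coordinate ring of $T_r$, and its support is denoted by $\supp_\zeta N$.

Thus $\supp_\zeta N$ lies in a closed set $V$ if and only if every Laurent polynomial vanishing on $V$ acts nilpotently on $N_\zeta$. When $N$ is cyclic, it is enough to check this on a generator.

\subsection{Newton polygons}
Let $F$ be a field with an automorphism $\sigma$, and let $F\langle L\rangle$ be the skew polynomial ring with $Lc=\sigma(c)L$. Given a $\sigma$-invariant real valuation $v$ on $F$ and $s\in\RR$, put
\[
v_s\Big(\sum_i c_iL^i\Big)=\min_i\big(v(c_i)+is\big).
\]
By looking at the largest index at which the minimum is attained, we get
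\begin{equation}\label{eqn:mult}
v_s(PP')=v_s(P)+v_s(P').
\end{equation}
The function $s\mapsto v_s(P)$ carries the same information as the lower convex hull of the points $(i,v(c_i))$.

Suppose that $F=F_0(M)$, and that $\sigma$ fixes $F_0$ and multiplies $M$ by a constant. Then the orders of vanishing $\ord_0$ and $\ord_\infty$ at $M=0,\infty$ are invariant valuations. The \emph{shape} of a monic $P\in F\langle L\rangle$ is the pair of functions
\[
s\mapsto(\ord_0)_s(P),\qquad s\mapsto(\ord_\infty)_s(P).
\]
We use the same word for monic polynomials in $F_0(x)[y]$.

If $\sum_{i\leq d}a_iL^i$ has polynomial coefficients, then the shape of $\sum_i(a_i/a_d)L^i$ records the lower and the upper boundary of its Newton polygon, each up to a vertical translation. In other words, it records the non-vertical sides.

\subsection{Curvature}
Suppose that $\sigma^m=1$; the order of $\sigma$ may be a proper divisor of $m$. Let $P\in F\langle L\rangle$ be monic of degree $d$. Then $L^m$ is central, and it acts $F$-linearly on the $d$-dimensional space $F\langle L\rangle/F\langle L\rangle P$. We denote its characteristic polynomial by $\chi_m(P)\in F[y]$.

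The matrix of $L^m$ is the product of the images of the companion matrix of $P$ under $1,\sigma,\dots,\sigma^{m-1}$. Hence $\chi_m(P)$ is compatible with reduction of coefficients. Applying $\sigma$ permutes the factors cyclically, so the coefficients of $\chi_m(P)$ are fixed by $\sigma$.

\begin{lem}\label{lem:curvature}
For every $\sigma$-invariant valuation $v$ and every $s\in\RR$, we have
\[
v_{ms}(\chi_m(P))=m\,v_s(P).
\]
In particular, if $F=F_0(M)$ is as above and $\chi_m(P)=B(M^m,y)$ with $B\in F_0(x)[y]$, then $B$ and $P$ have the same shape.
\end{lem}
\begin{proof}
Put $y=L^m$. Then $F\langle L\rangle$ is a free left $F[y]$ module with basis $1,L,\dots,L^{m-1}$, and
\[
v_s\Big(\sum_{i<m}g_i(y)L^i\Big)=\min_{i<m}\big(v_{ms}(g_i)+is\big).
\]
Extend $v_s$ by this formula to coefficients $g_i\in F(y)$.

Right multiplication by $P$ is an injective $F[y]$-linear map $\rho$, with cokernel $F\langle L\rangle/F\langle L\rangle P$. By the Smith normal form, $\det\rho=c\,\chi_m(P)$ for some $c\in F^\times$. By \eqref{eqn:mult}, $\rho$ increases $v_s$ by exactly $v_s(P)$. So the coefficient of $L^j$ in $\rho(L^i)$ has valuation at least $v_s(P)+(i-j)s$, and therefore
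\[
v_{ms}(\det\rho)\geq m\,v_s(P).
\]
The same argument for $\rho^{-1}$ gives the reverse inequality. Since $P$ and $\chi_m(P)$ are monic of the same degree, taking $s\ll0$ shows that $v(c)=0$.

For the last statement, note that the substitution $x=M^m$ multiplies $\ord_0$ and $\ord_\infty$ by $m$.
\end{proof}

\subsection{Symbols}
For a field $F$, the group $K_2(F)$ is generated by bimultiplicative symbols $\{a,b\}$, where $a,b\in F^\times$, subject to $\{a,1-a\}=0$. The symbols are skew-symmetric, and $\{a,-a\}=0$. We need three standard facts \cite{Mil}, \cite{BasTat}.
\begin{enumerate}
\item[(K1)] For any field extension $F\subseteq F'$, the kernel of $K_2(F)\to K_2(F')$ is torsion.
\item[(K2)] Let $v$ be a discrete valuation on $F$, with uniformizer $\varpi$ and residue field $\kappa$. There is a homomorphism $K_2(F)\to K_2(\kappa)$ which sends $\{\varpi^iu,\varpi^ju'\}$ to $\{\overline u,\overline{u'}\}$ for all units $u,u'$.
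\item[(K3)] In the same situation, sending $\{a,b\}$ to the residue of $(-1)^{v(a)v(b)}a^{v(b)}b^{-v(a)}$ defines a homomorphism $K_2(F)\to\kappa^\times$, called the tame symbol.
\end{enumerate}

\section{Hypergeometric multisums}

In this section we bound the supports of multisums at almost all roots of unity. We first describe the varieties that occur, and then follow the supports through the operations from which a multisum is built.

\subsection{Isotropic varieties}

\begin{defi}
A closed subset of $T_r$ is \emph{isotropic} if, for each of its irreducible components $V$, the element $\sum_{i=1}^r\{x_i,y_i\}$ is torsion in $K_2(\Qb(V))$.
\end{defi}

Finite unions, products and Galois conjugates of isotropic sets are isotropic. The torus $T_1$ is not isotropic, since the tame symbol of $\{x,y\}$ along $x=0$ is $y^{-1}$.

\begin{lem}\label{lem:isotropic}
Let $V\subseteq T_r$ be isotropic.
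\begin{enumerate}
\item Every closed subset of $V$ is isotropic.
\item Let $\pi$ be the projection which forgets $x_r$. Then $\overline{\pi(V)}\cap\{y_r=1\}$ is an isotropic subset of $T_{r-1}$. The same holds with the roles of $x_r$ and $y_r$ exchanged.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $V$ is irreducible. Let $V\to V'$ be a dominant morphism, and let $Z\subset V'$ be a prime divisor. A prime divisor above $Z$ in the normalization of $V'$ defines a discrete valuation on $\Qb(V')$. Extend it to a discrete valuation $v_Z$ on the finitely generated extension $\Qb(V)$. The residue field of $v_Z$ contains $\Qb(Z)$. An invertible regular function on $V'$ is a unit for $v_Z$, and its residue is its restriction to $Z$.

For (1), induction on the codimension reduces us to a prime divisor $Z\subset V$. Apply (K2) to $v_Z$, with $V'=V$, and then use (K1).

For (2), put $V'=\overline{\pi(V)}$. If $y_r=1$ on all of $V$, then $\{x_r,y_r\}=0$, and (K1) gives the claim. Otherwise, each component $Z$ of $V'\cap\{y_r=1\}$ is a prime divisor of $V'$. All coordinates except possibly $x_r$ are units for $v_Z$, and $y_r$ has residue $1$. The map in (K2) therefore sends $\{x_r,y_r\}$ to $0$, whatever the valuation of $x_r$ may be. It sends the remaining symbols to their restrictions to $Z$. We conclude by (K1). The last statement follows by skew-symmetry.
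\end{proof}

\subsection{Elimination}

\begin{defi}
A function $f:\ZZ^r\to\Qb(q)$ is \emph{admissible} if there is an isotropic set $V\subseteq T_r$ such that $\supp_\zeta(\cW_rf)\subseteq V$ for almost all roots of unity $\zeta$.
\end{defi}

It is essential that $V$ does not depend on $\zeta$. The next lemma says that eliminating a variable commutes with almost all specializations.

\begin{lem}\label{lem:elim}
Let $U$ be one of $M_r,L_r$, and let $\cW'\subset\cW_r$ be the subalgebra obtained by omitting $U^{\pm1}$. Put $N=\cW_rf$ and $N'=\cW'f$. Then $N'/(q-\zeta)N'\to N_\zeta$ is injective for almost all $\zeta$.
\end{lem}
\begin{proof}
It suffices to show that $N/N'$ has no $(q-\zeta)$-torsion for almost all $\zeta$. This $\cW'$ module need not be finitely generated, so we filter it. For an interval $I\subseteq\ZZ$, put $N_I=\sum_{i\in I}U^iN'$. This is a $\cW'$ submodule, because $U$ normalizes $\cW'$. The two chains
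\[
N'=N_{[0,0]}\subseteq N_{[0,1]}\subseteq\cdots,\qquad
N_{[0,\infty)}\subseteq N_{[-1,\infty)}\subseteq\cdots
\]
have unions $N_{[0,\infty)}$ and $N$, respectively. Multiplication by powers of $U$ identifies their successive quotients, as $R$ modules, with
\[
N'/(N'\cap N_{[-j,-1]})\quad(j\geq1),\qquad N'/(N'\cap N_{[1,\infty)}).
\]
The submodules $N'\cap N_{[-j,-1]}$ of the Noetherian module $N'$ increase with $j$, so they stabilize. Thus only finitely many quotients occur, and each is a finitely generated $\cW'$ module. Lemma \ref{lem:torsion} now applies.
\end{proof}

\begin{prop}\label{prop:closure}
The following operations preserve admissibility:
\begin{enumerate}
\item $R$-linear combinations;
\item the external product $f(n)g(n')$;
\item summation over $n_r$, provided that each sum has finitely many non-zero terms;
\item restriction to $n_r=0$;
\item composition with an integral affine map $\ZZ^{r'}\to\ZZ^r$;
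\item pointwise products.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V,V'$ be isotropic sets for $f,g$.

(1) The module $N=\cW_rf+\cW_rg$ has support in $V\cup V'$ at almost all $\zeta$. For a submodule $N''\subseteq N$, Lemma \ref{lem:torsion} applied to $N/N''$ shows that $N''_\zeta$ embeds in $N_\zeta$ for almost all $\zeta$.

(2) Every operator which annihilates $f$ or $g$ also annihilates the external product. Hence its support lies in $V\times V'$.

(3) Let $g$ now denote the sum, and use Lemma \ref{lem:elim} with $U=M_r$. Summation is a surjection $N'\to\cW_{r-1}g$ of $\cW'$ modules, where $L_r$ acts on the target as the identity. Let $A$ be a Laurent polynomial which does not involve $x_r$ and which vanishes on $\pi(V)$. For almost all $\zeta$, independently of $A$, it acts nilpotently on $N_\zeta$, and hence on $N'/(q-\zeta)N'$. So $A|_{y_r=1}$ acts nilpotently on $(\cW_{r-1}g)_\zeta$. This shows that
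\[
\supp_\zeta(\cW_{r-1}g)\subseteq\overline{\pi(V)}\cap\{y_r=1\},
\]
and the right-hand side is isotropic by Lemma \ref{lem:isotropic}.

(4) Repeat the proof of (3) with $U=L_r$. This time $M_r$ acts on the target as the identity.

(5) A translate of $f$ generates the same module as $f$. An element of $GL_r(\ZZ)$ acts by a monomial substitution on the $M_i$ and by the contragredient substitution on the $L_i$. It acts in the same way on the $x_i,y_i$, and it preserves $\sum\{x_i,y_i\}$ by bimultiplicativity. The constant function has support in $\{y=1\}$, so (2) allows us to add dummy variables. Finally, for an integer matrix $\Gamma$, the function $f(\Gamma n+c)$ is the restriction of $f(k+\Gamma n+c)$ to $k=0$.

(6) Restrict the external product to the diagonal.
\end{proof}

\subsection{Multisums}
For $n\geq0$, put
\[
e_\pm(n)=\prod_{j=1}^n(1-q^j)^{\pm1},
\]
and for $n<0$ put $e_\pm(n)=0$.

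\begin{defi}
A \emph{term} is a function on a lattice $\ZZ^r$ of the form
\[
(-1)^{\ell_0(n)}\,q^{Q(n)}\prod_{j=1}^{t}e_{\pm}(\ell_j(n)),
\]
where the $\ell_j$ are integral affine forms, the signs are arbitrary, and $Q$ is an integer-valued polynomial of degree at most $2$. A \emph{multisum} is a finite $\ZZ[q^{\pm1}]$-linear combination of functions $n\mapsto\sum_k\tau(n,k)$, where $\tau$ is a term which, for each $n$, is non-zero for only finitely many integer vectors $k$.
\end{defi}

\begin{thm}\label{thm:admissible}
Every multisum is admissible.
\end{thm}
\begin{proof}
An integer-valued polynomial of degree at most $2$ is an integral combination of expressions $\binom{\ell}{2}$, with $\ell$ an integral affine form. By Proposition \ref{prop:closure}, it is therefore enough to treat $(-1)^n$, $q^{\pm\binom n2}$ and $e_\pm(n)$.

Suppose that $U\in\cW_1$ fixes the generator of a cyclic module, and that $U^m$ becomes a Laurent polynomial $u(x,y)$ at $q=\zeta$. Then the support lies in $\{u=1\}$. Using $\zeta^{\binom m2}=\pm1$ and $\prod_{j=1}^m(1-\zeta^jM)=1-M^m$, we find:
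\[
\begin{array}{c|c|c}
\text{function}&U&\text{the support lies in}\\ \hline
(-1)^n&-L&y^2=1\\
q^{\pm\binom n2}&M^{\mp1}L&y^2=x^{\pm2}\\
e_-(n)&(1-qM)L&(1-x)y=1
\end{array}
\]
For $e_+$, take $U=(1-M)L^{-1}$. Then $(1-U)e_+=\delta$, the indicator function of $\{0\}$, and $M\delta=\delta$. The submodule $\cW_1\delta$ has support in $\{x=1\}$, and the quotient by it has support in $\{y=1-x\}$. By right exactness, the support of $\cW_1e_+$ lies in the union.

All these curves are isotropic, by the relations $\{a,1-a\}=\{a,-a\}=0$.
\end{proof}

\section{Recursions of coloured Jones polynomials}

\subsection{The state sum}

\begin{lem}\label{lem:statesum}
For every knot $K$, the function $J_K$, extended by zero to $n\leq0$, is a multisum.
\end{lem}
\begin{proof}
The $R$-matrix state sum \cite[Sec.\ 3]{GarLe} expresses $J_K(n)$ as a finite sum over the integer vectors $k$ satisfying a system of affine inequalities in $(n,k)$. The summand has the form of a term, except that $Q$ may take non-integral rational values.

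An inequality $\ell\geq0$, including $n-1\geq0$, is imposed by the factor $e_+(\ell)e_-(\ell)$. Since $J_K(n)\in\QQ(q)$, the summands with $Q\notin\ZZ$ cancel. Choose $c\geq1$ such that $Q$ modulo $\ZZ$ has period $c$ in each variable. The remaining summands then fill finitely many cosets
\[
(n,k)=c(n',k')+(n_0,k_0),
\]
on each of which $Q$ is an integer-valued polynomial in $(n',k')$. Sum over $(n',k')$, and impose the equation $\ell:=n-cn'-n_0=0$ by the factor $e_-(\ell)e_-(-\ell)$.
\end{proof}

Now let $f:\ZZ\to\QQ(q)$ be any multisum, and fix an isotropic set $V\subset T_1$ for it. Since $V\neq T_1$, the module $\cW_1f$ is not free, so $f$ has a non-zero annihilator. As $f$ takes values in $\QQ(q)$, this annihilator is spanned by operators with rational coefficients.

Put $F=\QQ(q,M)$ and $\sigma(M)=qM$. The operators in $F\langle L\rangle$ which annihilate $f$ after multiplication by a suitable non-zero polynomial in $q,M$ form a non-zero left ideal. Let $P$ be its monic generator. We clear denominators to obtain
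\[
\Ah_f=a_dP=\sum_{i=0}^da_i(q,M)L^i,
\]
with coprime $a_i\in\ZZ[q,M]$. We have $a_0\neq0$, because $L$ is invertible. For $f=J_K$, this is the operator $\Ah_K$.

When $a_d(\xi,M)\neq0$, we write $P_\xi$ for the specialization of $P$ at $q=\xi$.

\subsection{Almost all roots of unity}
Let $\cB$ be the set of monic polynomials $B\in\Qb(x)[y]$ of degree $d$ which have the same shape as $P$, and whose irreducible factors define curves contained in $V$. This set is \emph{finite}, because $V$ contains only finitely many irreducible curves.

\begin{prop}\label{prop:finite}
For almost all roots of unity $\zeta$, the operator $P_\zeta$ is defined, and
\[
\chi_m(P_\zeta)=B_\zeta(M^m,y)\quad\text{for some }B_\zeta\in\cB,
\]
where $m$ is the order of $\zeta$.
\end{prop}
\begin{proof}
We discard the $\zeta$ at which the support is not contained in $V$. We also discard those at which a non-zero coefficient of some $M^jL^i$ in $\Ah_f$ vanishes. For the remaining $\zeta$, the operator $P_\zeta$ is defined, it has the same shape as $P$, and its constant term is non-zero. So $L$ acts bijectively on
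\[
E=\Qb(M)\langle L\rangle/\Qb(M)\langle L\rangle P_\zeta.
\]
The coefficients of $\chi_m(P_\zeta)$ are fixed by $M\mapsto\zeta M$. Hence $\chi_m(P_\zeta)=B_\zeta(M^m,y)$ for some monic $B_\zeta\in\Qb(x)[y]$, and $B_\zeta$ has the shape of $P$ by Lemma \ref{lem:curvature}.

Let $A\in\Qb[x,y]$ vanish on $V$. There are $t\geq1$ and $U\in\cW_1$ such that
\[
A(M^m,L^m)^t-(q-\zeta)U
\]
annihilates $f$. After multiplication by a power of $L$, this operator is a left multiple of $P$. The local ring of $\Qb[q,M]$ at $(q-\zeta)$ is $\sigma$-stable, and it contains the coefficients of the monic operator $P$. By the division algorithm, the cofactor also has coefficients in this ring, and we may put $q=\zeta$.

It follows that the central element $A(M^m,L^m)^t$ kills the generator of $E$, and hence all of $E$. So every irreducible factor of $B_\zeta$ divides $A$ in $\Qb(x)[y]$. This holds for all $A$ vanishing on $V$, which gives $B_\zeta\in\cB$.
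\end{proof}

\subsection{Specializing $q$}
We can now remove all the exceptions.

\begin{thm}\label{thm:polygon}
Let $f:\ZZ\to\QQ(q)$ be a multisum, for example $f=J_K$ for any knot $K$. For every $\xi\in\CC^\times$, the following hold.
\begin{enumerate}
\item The polynomials $a_0(\xi,M)$ and $a_d(\xi,M)$ are non-zero.
\item The lower and the upper boundary of the Newton polygon of $\Ah_f|_{q=\xi}$ are vertical translates of those of $\Ah_f$.
\end{enumerate}
\end{thm}
\begin{proof}
There is nothing to prove for transcendental $\xi$, so let $\xi\in\Qb^\times$. For each non-zero $a_i$, write
\[
a_i=(q-\xi)^{\nu_i}b_i(q,M),\qquad b_i(\xi,M)\neq0.
\]
Since the $a_i$ are coprime, $\min_i\nu_i=0$.

Write every coefficient of every $B\in\cB$ as a quotient of two polynomials in $x$. Choose a prime $p$, and a valuation of $\Qb$ above $p$, for which the following finitely many numbers are units: $\xi$, the non-zero coefficients of these polynomials, and the non-zero coefficients of the $b_i(q,M)$ and the $b_i(\xi,M)$. Every large $p$ will do. Let $\gamma$ be the Gauss extension of this valuation to $\Qb(M)$, so that $\gamma$ of a polynomial is the least valuation of a coefficient.

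The residue of $\xi$ lifts to a root of unity, and we may multiply this lift by any root of unity of $p$-power order. So infinitely many roots of unity are congruent to $\xi$. Choose one, $\zeta\neq\xi$, to which Proposition \ref{prop:finite} applies. Let $m$ be its order, and put $B=B_\zeta$.

The valuation $\gamma$ is invariant under $M\mapsto\zeta M$. By the choice of $p$,
\begin{equation}\label{eqn:gauss}
\gamma(a_i(\zeta,M))=\nu_i\,\gamma(\zeta-\xi),\qquad 0<\gamma(\zeta-\xi)<\infty.
\end{equation}
On the other hand, all non-zero coefficients of $\chi_m(P_\zeta)=B(M^m,y)$, including the constant term, have $\gamma=0$. Lemma \ref{lem:curvature} gives
\[
\gamma_s(P_\zeta)=\min(0,ds)\qquad(s\in\RR).
\]
Taking $s=0$ and $s\gg0$, and using \eqref{eqn:gauss}, we get $\nu_i\geq\nu_d$ for all $i$ and $\nu_0=\nu_d$. Hence $\nu_0=\nu_d=0$, which is (1).

Consequently, $P_\xi$ and $P_\zeta$ have $\gamma$-integral coefficients, and they have the same reduction $\overline P\in\overline{\FF}_p(M)\langle L\rangle$. The induced automorphism of $\overline{\FF}_p(M)$ satisfies $\sigma^m=1$, and
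\begin{equation}\label{eqn:reduce}
\chi_m(\overline P)=\overline B(M^m,y).
\end{equation}
By Lemma \ref{lem:curvature}, now in characteristic $p$, the shapes of $\overline P$ and $\overline B$ agree. By the choice of $p$, these are the shapes of $P_\xi$ and of $B$. Finally, $B\in\cB$ has the shape of $P$. This proves (2).
\end{proof}

We define the \emph{classical limit} $B_f(x,y)\in\ZZ[x,y]$ to be $\sum_ia_i(1,x)y^i$ divided by the greatest common divisor of the $a_i(1,x)$ in $\ZZ[x]$. For $f=J_K$ we write $B_K$.

Garoufalidis \cite{Gar-degree}, \cite{Gar-tropical} proved that the lowest and the highest degree of $J_K(n)$ are quadratic quasi-polynomials for large $n$. He also proved that if $c$ is a value of the coefficient of $n^2$, then $-2c$ is the slope of a non-vertical side of the Newton polygon of $\Ah_K$. The numbers $4c$ are the \emph{Jones slopes} of $K$.

Let $A_K(x,y)$ be the $A$-polynomial, including the abelian factor $y-1$. Here $x$ and $y$ are eigenvalues of the meridian and the longitude. We use the orientation convention of the AJ conjecture. In it, the negative of the slope of each side of the Newton polygon of $A_K$ is a boundary slope \cite{CCGLS}.

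\begin{cor}\label{cor:slopes}
For every knot $K$, each Jones slope is the negative of the slope of a side of the Newton polygon of $B_K(x^2,y)$. In particular, if every irreducible factor of $B_K(x^2,y)$ divides $A_K(x,y)$, then every Jones slope of $K$ is a boundary slope.
\end{cor}
\begin{proof}
The first statement is Theorem \ref{thm:polygon} with $\xi=1$. For the second, recall that the Newton polygon of a product is the Minkowski sum of those of its factors.
\end{proof}

\begin{rem}
The hypothesis of the second statement is one inclusion of the AJ conjecture. Neither the other inclusion nor the multiplicities are needed.
\end{rem}

\subsection{Classical limits}
The coefficients of $B_f$ along a side of its Newton polygon form a polynomial in one variable, called the \emph{edge polynomial} of that side.

\begin{thm}\label{thm:K2}
Let $f:\ZZ\to\QQ(q)$ be a multisum, for example $f=J_K$ for any knot $K$.
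\begin{enumerate}
\item The symbol $\{x,y\}$ is torsion in $K_2$ of the function field of each component of $\{B_f=0\}$.
\item The coefficients of $B_f$ at the vertices of its Newton polygon are $\pm1$, and each edge polynomial is, up to sign, a product of cyclotomic polynomials.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thm:polygon}, $P_1$ is defined. We regard it as an element of $\QQ(x)[y]$. Repeat the proof of that theorem with $\xi=1$, taking $p$ so large that no element of $\cB\setminus\{P_1\}$ has the same reduction as $P_1$.

Now $m$ is a power of $p$, the induced automorphism $\sigma$ is trivial, and $\overline P$ has coefficients in $\FF_p(M)$. The roots of $\chi_m(\overline P)$ are the $m$th powers of the roots of $\overline P$. Applying the Frobenius, we get
\[
\chi_m(\overline P)=\overline P(M^m,y).
\]
Together with \eqref{eqn:reduce}, this gives $\overline P=\overline B$. Hence $P_1=B\in\cB$, and the curve $\{B_f=0\}$ is a union of components of $V$. This proves (1).

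Part (2) follows from (1) by tame symbols; for $A$-polynomials it is due to \cite{CCGLS} and \cite{CooLon}. Let $\lambda$ be a root of the edge polynomial of a side with primitive direction $(i,j)$. By the Newton--Puiseux theorem, $\lambda$ is the value of $y^ix^j$ at a place $v$ of some component, with $(v(x),v(y))\neq(0,0)$. The tame symbol of $\{x,y\}$ at $v$ is $\pm\lambda^k$ for some $k\neq0$. So $\lambda$ is a root of unity. It follows that all vertex coefficients are $\pm c$ for one integer $c\geq1$, and that every edge polynomial is $\pm c$ times a product of cyclotomic polynomials.

Suppose that a prime $p$ divides $c$. Then $p$ divides the coefficient of $y^d$ in $B_f$, but it does not divide $B_f$. Choose a number field $k$ over which all components are defined, and over which their symbols are already torsion. Consider the Gauss valuation of $k(x)$ at a prime above $p$. Some root $y$ of $B_f$ is not integral for it. So it extends to a discrete valuation $v$ on the function field of a component, with $v(x)=0$ and $v(y)<0$. The tame symbol is $\overline x^{\,v(y)}$. This is not torsion, because $\overline x$ is transcendental over $\FF_p$. The contradiction shows that $c=1$.
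\end{proof}

\subsection{Several variables}
Let $f:\ZZ^r\to\QQ(q)$ be a multisum. Let $\cW_r^\ZZ\subset\cW_r$ consist of the operators with coefficients in $\ZZ[q^{\pm1}]$, and let $I\subseteq\cW_r^\ZZ$ be the annihilator of $f$. The \emph{characteristic variety} $\Ch(f)\subseteq T_r$ is the zero set of the ideal $I|_{q=1}$.

\begin{thm}\label{thm:several}
The characteristic variety of every multisum is isotropic.
\end{thm}
\begin{proof}
Choose an isotropic set $V$ for $f$. After adding its Galois conjugates, we may assume that it is defined over $\QQ$. By Lemma \ref{lem:isotropic}, it suffices to show that each polynomial $A$ with integer coefficients which vanishes on $V$ also vanishes on $\Ch(f)$.

Put $H=\cW_r^\ZZ f$, so that $H\otimes\Qb=\cW_rf$. The quotient $H_1=H/(q-1)H$ is the Laurent polynomial ring over $\ZZ$ modulo $I|_{q=1}$. It is Noetherian, so it has no $p$-torsion for large primes $p$.

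For such $p$, let $\Phi_p(q)$ be the cyclotomic polynomial. Suppose that $(q-1)u=\Phi_pw$ in $H$. Then $pw=0$ in $H_1$, so $w=(q-1)w'$, and therefore $u=\Phi_pw'$. Thus $q-1$ acts injectively on $H/\Phi_pH$. So does $p$, which is a unit times $(q-1)^{p-1}$ modulo $\Phi_p$.

Let $p$ be large and let $\zeta$ have order $p$. Some element $A(M^p,L^p)^tf$ vanishes in
\[
(\cW_rf)_\zeta=(H/\Phi_pH)\otimes_{\ZZ[\zeta]}\Qb.
\]
It is therefore a torsion element of $H/\Phi_pH$, and its order is prime to $p$. Hence it vanishes in the further quotient $H_1/pH_1$, where it equals $A^{pt}$. If $A(z)\neq0$ for some $z\in\Ch(f)$, then reducing $z$ at a place above a large $p$ gives a contradiction.
\end{proof}

\begin{rem}
This applies to every link. Multiplying its coloured Jones function by $q^{c(n)}$, for a suitable quadratic polynomial $c$ in the colours, makes it take values in $\ZZ[q^{\pm1}]$ \cite{Le-int}. The proof of Lemma \ref{lem:statesum} then shows that the product is a multisum.
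\end{rem}

\section{Vertical sides}
\label{sec:vertical}

Theorem \ref{thm:polygon} allows the lower and the upper boundary to move towards each other at $q=1$. We now show that this happens for an actual knot. As before, $F=\QQ(q,M)$ and $\sigma(M)=qM$.

\subsection{The torus knots $T(2,b)$}
Let $b$ be odd, with $|b|\geq3$. The Rosso--Jones formula \cite{RosJon}, \cite{Mor} gives
\[
J_{T(2,b)}(n)=\frac{q^{b(n^2-1)/2}}{q^{n/2}-q^{-n/2}}
\sum_{j=0}^{n-1}(-1)^{n-1-j}q^{-bj(j+1)/2}\big(q^{j+1/2}-q^{-j-1/2}\big).
\]
Put $w_b(n)=(1-q^n)J_{T(2,b)}(n)$. Splitting off the last summand gives the known recursion \cite{Hik}
\begin{equation}\label{eqn:torus}
Lw_b=\alpha_bw_b+\beta_b,\qquad
\alpha_b=-q^{(b+1)/2}M^b,\qquad
\beta_b=M^{(b-1)/2}(1-qM^2).
\end{equation}

The equation $\sigma(\phi)=\alpha_b\phi+\beta_b$ has no solution in $F$. Indeed, the set of poles $M\neq0,\infty$ of a solution would be stable under multiplication by $q$, and hence empty. But for a non-zero Laurent polynomial $\phi$, the extreme exponents of $M$ in $\sigma(\phi)-\alpha_b\phi$ differ by at least $|b|$, whereas those in $\beta_b$ differ by $2$.

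The equation does have a solution $\phi_b\in\ZZ[q^{\pm1}]((M))$. It is found by iteration, starting from $\sigma^{-1}(\beta_b)$ when $b>0$ and from $-\beta_b/\alpha_b$ when $b<0$. Writing $\doteq$ for equality up to a power of $q$, we get
\begin{equation}\label{eqn:phi}
\phi_b\doteq M^{(|b|-1)/2}\cdot
\begin{cases}
1-q^{-1}M^2-q^{1-b}M^b+O(M^{b+1})&\text{if }b>0,\\
1-qM^2+O(M^{|b|})&\text{if }b<0.
\end{cases}
\end{equation}

\subsection{Connected sums}
Let $\Sigma$ be a finite set of odd integers of absolute value at least $3$, and let $K$ be the connected sum of the knots $T(2,b)$, $b\in\Sigma$. For $S\subseteq\Sigma$, put
\[
w_S=\prod_{b\in S}w_b,\qquad\alpha_S=\prod_{b\in S}\alpha_b,\qquad b_S=\sum_{b\in S}b=\ord_0\alpha_S.
\]
Then $J_K=(1-M)^{-|\Sigma|}w_\Sigma$. For $\alpha\in F^\times$, put $\Ah_K^\alpha=\sum_ia_i(\alpha L)^i$. We let $L$ act on Laurent series in $M$ by $\sigma$.

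\begin{lem}\label{lem:sums}
With this notation, the following hold.
\begin{enumerate}
\item For each $S\subseteq\Sigma$, the operator $\Ah_K^{\alpha_S}$ annihilates $(1-M)^{-|\Sigma|}\prod_{b\notin S}\phi_b$.
\item For $s\in\ZZ$, the indices $i$ at which $\ord_0(a_i)+is$ is least differ from one another by at most the number of subsets $S$ with $b_S=s$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cV$ be the $F$-vector space with basis the formal products $w_S$. Let $L$ act on it $\sigma$-semilinearly, by multiplying out \eqref{eqn:torus}. Ordering the subsets by size gives a complete flag of $L$-stable subspaces, on whose quotients $L$ acts through the $\alpha_S$.

There is an $L$-equivariant map from $\cV$ to the $F$-algebra of germs of sequences at $n=+\infty$. We claim that it is injective. If not, the first non-zero intersection of its kernel with the flag is an $L$-stable line, spanned by some $z=\sum_Sc_Sw_S$. Choose $S$ of largest size with $c_S\neq0$, and scale $z$ so that $c_S=1$. Then $S\neq\emptyset$ and $Lz=\alpha_Sz$.

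If $|S'|=|S|$ and $c_{S'}\neq0$, then $\sigma(c_{S'})\alpha_{S'}=\alpha_Sc_{S'}$, so $b_{S'}=b_S$. Pick $b\in S$, and put $T=S\setminus\{b\}$. The elements of $\Sigma$ are distinct, so $S$ is the only such $S'$ containing $T$. Comparing the coefficients of $w_T$ now gives
\[
\sigma(c_T)+\beta_b=\alpha_bc_T.
\]
Then $-c_T\in F$ solves $\sigma(\phi)=\alpha_b\phi+\beta_b$, which is impossible. This proves the claim. Hence $\Ah_K$ generates the annihilator of $(1-M)^{-|\Sigma|}w_\Sigma$ in $\cV$.

For (1), consider the $F$-linear map $\cV\to\QQ(q)((M))$ which sends $w_T$ to $\prod_{b\in T\setminus S}\phi_b$ if $T\supseteq S$, and to $0$ otherwise. Checking one $b$ at a time, we see that it intertwines $L$ with $\alpha_SL$.

For (2), intersect the flag with the submodule generated by $J_K$. This factors $a_d^{-1}\Ah_K$ into operators $L-\alpha_S\sigma(r_S)/r_S$, with $r_S\in F^\times$ and with each $S$ occurring at most once. Such a factor has $(\ord_0)_s=\min(s,b_S)$. The statement follows from \eqref{eqn:mult} on comparing the changes of slope at $s$.
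\end{proof}

\subsection{A knot which is not good}

\begin{thm}\label{thm:notgood}
Let $K$ be the connected sum of the knots $T(2,b)$ with $b$ in
\[
\Sigma=\{5,\,7,\,9,\,21,\,-43,\,-129,\,-215,\,-387\}.
\]
Then the Newton polygon of $\Ah_K|_{q=1}$ is strictly smaller than that of $\Ah_K$.
\end{thm}
\begin{proof}
The negative elements of $\Sigma$ are $-43$ times $1,3,5,9$, and the positive ones add up to $42$. So exactly four subsets have $b_S=21-387$. Their positive part is $\{21\}$ or $\{5,7,9\}$, and their negative part is $\{-387\}$ or $\{-43,-129,-215\}$. We have
\[
\alpha_5\alpha_7\alpha_9=q\,\alpha_{21},\qquad
\alpha_{-43}\alpha_{-129}\alpha_{-215}=q\,\alpha_{-387}.
\]
Put $\alpha=\alpha_{21}\alpha_{-387}$, and note that $(\alpha L)M=M(q\alpha L)$. By Lemma \ref{lem:sums}(1), the operator $\Ah_K^\alpha$ annihilates $\psi$, $\psi X$, $\psi Y$ and $\psi XY$, where
\[
\psi=\frac{M^2\phi_{21}\phi_{-387}}{(1-M)^8},\qquad
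X\doteq\frac{\phi_5\phi_7\phi_9}{M\phi_{21}},\qquad
Y\doteq\frac{\phi_{-43}\phi_{-129}\phi_{-215}}{M\phi_{-387}}.
\]
These are units of $\ZZ[q^{\pm1}]((M))$. By \eqref{eqn:phi}, we may normalize so that
\begin{align*}
X&=M^{-2}-2q^{-1}+q^{-2}M^2-q^{-4}M^3+O(M^4),\\
Y&=M^{-2}-2q+q^2M^2+O(M^4).
\end{align*}
Then
\[
Z:=Y-X+2q-2q^{-1}=(q^2-q^{-2})M^2+q^{-4}M^3+O(M^4).
\]
Let $\psi_1,\dots,\psi_4$ be the solutions $\psi XY,\ \psi X,\ \psi,\ \psi Z$. Relative to $\psi$, their orders at $M=0$ are
\begin{equation}\label{eqn:orders}
-4,\,-2,\,0,\,2\quad\text{for generic }q,\qquad
-4,\,-2,\,0,\,3\quad\text{at }q=1.
\end{equation}

Multiply $\Ah_K^\alpha$ by a power of $M$ so that it becomes $\sum_{k\geq0}M^kA_k(L)$ with $A_0\neq0$. A solution of order $e$ satisfies $A_0(q^e)=0$, so $A_0$ has four distinct non-zero roots. By Lemma \ref{lem:sums}(2), it follows that $A_0=uL^jD_0(L)$, where $u$ is a scalar, $D_0$ is monic of degree $4$, and $D_0(0)\neq0$. Up to powers of $q$, the scalars $u$ and $uD_0(0)$ are the coefficients of $\Ah_K$ at two vertices of its polygon.

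Suppose that the polygon is unchanged at $q=1$. Then $u$ and $D_0(0)$ are units of $\Lambda=\QQ[[q-1]]$. We construct a factorization
\[
\sum_kM^kA_k=CD,\qquad C=\sum_{k\geq0}M^kC_k(L),\qquad D=\sum_{k\geq0}M^kD_k(L),
\]
over $\Lambda$, with $C_0=uL^j$, with $\deg C_k\leq d-4$, and with $\deg D_k<4$ for $k\geq1$. The equation at order $k\geq1$ is
\[
C_kD_0+uq^{jk}L^jD_k=A_k-\sum_{0<l<k}C_{k-l}(q^lL)D_l(L).
\]
It determines $D_k$, because $L$ is invertible modulo $D_0$. It then determines $C_k$ by division.

The operator $C$ does not kill the lowest term of a non-zero series. Hence $D\psi_i=0$ for all $i$. As $D$ is monic of order $4$, the determinant $W=\det(\sigma^l\psi_i)$, where $0\leq l\leq3$ and $1\leq i\leq4$, satisfies
\begin{equation}\label{eqn:casorati}
\sigma(W)=cW,
\end{equation}
where $c\in\Lambda[[M]]$ is the coefficient of $L^0$ in $D$.

The operator $\partial=(\sigma-1)/(q-1)$ preserves $\Lambda((M))$, and at $q=1$ it becomes $M\frac{d}{dM}$. Row operations give $W=(q-1)^6\det(\partial^l\psi_i)$. For series of distinct orders, the order of this determinant is the sum of the orders, by the Vandermonde formula. This is true both for generic $q$ and at $q=1$. So \eqref{eqn:orders} gives
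\[
W=(q-1)^6M^e\,g(M),\qquad g=g_0+g_1M+\cdots\in\Lambda[[M]],
\]
where $g_0$ is a non-zero non-unit and $g_1$ is a unit.

By Hensel's lemma, $g$ has exactly one zero $\mu$ in the maximal ideal of $\Lambda$, and $\mu\neq0$. But \eqref{eqn:casorati} says that $q^eg(qM)=c\,g(M)$, so $q\mu$ is a second such zero. This contradiction proves the theorem.
\end{proof}

\begin{rem}
The proof shows that a vertex on the lower boundary disappears at $q=1$. By Theorem \ref{thm:polygon}, the whole lower boundary moves up by a translation, and both vertical sides become shorter. Thus the translations in that theorem cannot be omitted.
\end{rem}

\section{Questions}
\label{sec:questions}

We close with some problems that our methods do not address.
\begin{enumerate}
\item The closure in Lemma \ref{lem:isotropic}(2) may add components on which a summation variable tends to $0$ or $\infty$. Which of these components occur in $B_K$, and what do they mean for the knot complement?

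\item The knot in Theorem \ref{thm:notgood} is composite. Is there a hyperbolic knot whose vertical sides shrink?

\item Theorem \ref{thm:K2} gives a necessary condition on the classical limit of a multisum. Is every isotropic curve which is not vertical a component of such a limit?

\item Lemma \ref{lem:elim} is not effective. Can the exceptional roots of unity be bounded in terms of a knot diagram?
\end{enumerate}

\end{document}
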